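\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}

\title{Monogenic abelian fields of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A number field is called monogenic if its ring of integers has a power basis. Hasse asked for a characterization of these fields. We answer his question for abelian fields of odd degree $n\geq 5$: such a field is monogenic if and only if it is the maximal real subfield of a cyclotomic field of prime power conductor. This holds for every such $n$, without exceptional fields. In particular, no non-cyclic abelian field of odd degree is monogenic.

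We also determine the monogenic subfields of any degree $\geq 4$ of the cyclotomic fields of odd prime power conductor. The proofs combine congruences for quotients of differences of conjugates with the Galois module structure of the unit group and Stepanov's method.

Our results extend work of M.-N. Gras from 1986, who settled the case of prime degree.
\end{abstract}

\maketitle

\section{Introduction}\label{section1}

\textbf{Summary.} A number field $K$ with ring of integers $\OO_K$ is \emph{monogenic} if $\OO_K=\Zz[\alpha]$ for some $\alpha$. Let $\zeta_f$ be a primitive $f$-th root of unity and put $\Qq(\zeta_f)^+:=\Qq(\zeta_f+\zeta_f^{-1})$. The fields $\Qq(\zeta_f)$ and $\Qq(\zeta_f)^+$ are monogenic. We show that in odd degree $\geq 5$ there are no other monogenic abelian fields. We prove the same in every degree $\geq 4$ for abelian fields whose conductor is a power of an odd prime.
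\vskip0.2cm

\textbf{Background and results.} In the 1960s Hasse asked for an arithmetic characterization of the monogenic number fields; see \cite{N09} and the appendix of \cite{EG24}. By work of Gy\H{o}ry one can decide for any given field whether it is monogenic, see \cite{EG17}, but such an algorithm does not tell which members of an infinite family are monogenic.

Much of the work on Hasse's problem concerns abelian extensions of $\Qq$. Every quadratic field is monogenic. Among the cyclic cubic fields, infinitely many are monogenic and infinitely many are not \cite{DK77}; a characterization can be found in \cite{KS19}. M.-N. Gras discovered that the situation changes in higher degree. In \cite{G86a} she proved the following.

\begin{thmalpha}\label{thmA}
A cyclic field $K$ of prime degree $\ell\geq 5$ is monogenic if and only if $p=2\ell+1$ is a prime and $K=\Qq(\zeta_p)^+$.
\end{thmalpha}

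For composite degrees she obtained necessary conditions in the form of congruences modulo the ramified primes \cite{G84}, \cite{G86b}. These were extended to a more general setting by G. Gras \cite{GG88}. They imply a finiteness result, see \cite{G86b} and \cite[Section 7.3]{EG17}.

\begin{thmalpha}\label{thmB}
For every $n\geq 5$ coprime with $6$, there are only finitely many monogenic abelian fields of degree $n$.
\end{thmalpha}

Theorem \ref{thmB} does not say which fields occur, and it leaves out the degrees divisible by $3$. Gras observed in \cite{G84} that the only monogenic abelian fields of degree $>4$ then known were cyclotomic fields and certain of their subfields of index $2$. Our main result shows that in odd degree this list is complete.

\begin{theorem}\label{thm1.1}
Let $K$ be an abelian number field of odd degree $n\geq 5$. Then $K$ is monogenic if and only if $K=\Qq(\zeta_{p^k})^+$ for some prime $p\equiv 3\md{4}$ and some integer $k\geq 1$.
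\end{theorem}

By what was said above, the statement is false for $n=3$. If only one prime ramifies, then we can allow even degrees as well.

\begin{theorem}\label{thm1.2}
Let $p$ be an odd prime, and let $K$ be a subfield of $\Qq(\zeta_{p^k})$ of degree $n\geq 4$. Then $K$ is monogenic if and only if $K=\Qq(\zeta_{p^j})$ or $K=\Qq(\zeta_{p^j})^+$ for some $j\leq k$.
\end{theorem}

In particular, a Gaussian period of degree $n\geq 4$ and prime conductor $p$ generates a power integral basis only if $p=n+1$ or $p=2n+1$. This was conjectured by Gallas \cite{Ga20} on the basis of computations.

As a consequence of Theorem \ref{thm1.1} we obtain a uniform version of Theorem \ref{thmB}, valid for all odd degrees $\geq 5$.

\begin{theorem}\label{thm1.3}
Let $n\geq 5$ be odd. Then there are at most two monogenic abelian fields of degree $n$, and these are cyclic. There is at least one if and only if $2n=p^{k-1}(p-1)$ for some odd prime $p$ and some $k\geq 1$.
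\end{theorem}

For instance, there are two such fields for $n=9$ and $n=21$, there is one for $n=15$ and $n=27$, and there is none for $n=25$. Apart from Theorem \ref{thm1.2} we prove nothing about even degrees, where Hasse's problem for abelian fields remains open.

We comment on the proof of Theorem \ref{thm1.1}. Let $\OO_K=\Zz[\alpha]$. Many quotients of differences of conjugates of $\alpha$ are units. Some of these units are congruent to a rational integer modulo all prime ideals above a ramified prime $p$, and taking norms gives the conditions of Gras. These are of the shape $c^{n}\equiv\pm1\md{p}$, and they become weak when $n$ is large compared with the ramification index of $p$. We add two ingredients, both of which compare different ramified primes. The first is a sign argument. It shows that if no prime is totally ramified, then the inertia groups cover more than half of the Galois group, so that many primes ramify. The second is that the unit group of a cyclic field has only small quotients with trivial Galois action. For most ramified primes, this allows us to replace the exponent $n$ in the conditions of Gras by $n/e$, where $e$ is the exponent of the Galois group. But there are not enough primes satisfying these stronger conditions. The case of a totally ramified prime is treated with the version of Stepanov's method due to Hanson and Petridis \cite{HP21}.

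Section \ref{section2} contains the basic congruences and the sign argument. In Section \ref{section3} we study the Galois action on units, and in Section \ref{section4} we prove some lemmas over finite fields. Section \ref{section5} deals with fields having a totally ramified prime, and in Section \ref{section6} we show that such a prime always exists. Theorems \ref{thm1.1}--\ref{thm1.3} are deduced in Section \ref{section7}.

\section{Lemmas on differences of conjugates}\label{section2}

Let $K$ be an abelian number field of degree $n\geq 2$ with Galois group $G$, and write $N$ for the norm from $K$ to $\Qq$. Suppose that $\OO_K=\Zz[\alpha]$. For $g\in G$ put
\[
x_g:=\alpha-g(\alpha),\qquad d_g:=N(x_g).
\]
Then
\begin{equation}\label{eq2.1}
x_{g\gamma}=x_g+g(x_\gamma)\quad\text{for } g,\gamma\in G.
\end{equation}
Since every $y\in\OO_K$ is a polynomial in $\alpha$ with integer coefficients, $x_g\OO_K$ is the ideal generated by all numbers $y-g(y)$ with $y\in\OO_K$. As $G$ is abelian, this ideal is stable under $G$. By \eqref{eq2.1}, $x_g$ then divides $x_{g^k}$ for all $k$. Consequently,
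\begin{equation}\label{eq2.2}
\frac{\gamma(x_g)}{x_g}\in\OO_K^*\ \text{ for } \gamma\in G,\qquad
\frac{x_{g'}}{x_g}\in\OO_K^*\ \text{ if } \langle g'\rangle=\langle g\rangle,
\end{equation}
whenever $g\neq 1$.

Let $p$ be a prime number. The exponent of a prime ideal $\fp\mid p$ in $x_g$ does not depend on $\fp$. We denote it by $v_p(g)$, with $v_p(1)=\infty$. The $i$-th ramification group at $p$ is $\{g\in G:\, v_p(g)\geq i+1\}$. For $i=0$ this is the inertia group, which we denote by $I_p$. A ramified prime $p$ is called \emph{wild} if $p$ divides $|I_p|$, and \emph{tame} otherwise.

We recall some standard facts, see \cite[Chap. IV]{S79}. By Minkowski's theorem, the inertia groups generate $G$. By the Kronecker--Weber theorem, $I_p$ is a quotient of the group $\Zz_p^*$ of $p$-adic units. So $2$ is unramified if $n$ is odd. If $p$ is odd, then $I_p$ is cyclic, and
\begin{equation}\label{eq2.3}
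\text{a wild prime $p$ is the largest prime factor of $|I_p|$.}
\end{equation}
Further, if $p$ is odd and ramified, then
\begin{equation}\label{eq2.4}
v_p(\sigma)\in\{1,2\}\quad\text{for every generator $\sigma$ of $I_p$.}
\end{equation}
Indeed, otherwise $I_p$ would equal the second ramification group, both in the lower and in the upper numbering. The latter is the image of $1+p^2\Zz_p$. So $I_p$ would be a $p$-group consisting of $p$-th powers, hence trivial.

Let $\fP_p$ be the product of the prime ideals of $\OO_K$ above $p$. For $u\in K^*$ and $c\in\Ff_p^*$ we write $u\equiv c\md{\fP_p}$ if at every prime ideal above $p$, the number $u$ is a unit with residue $c$. In that case all conjugates of $u$ satisfy the same congruence, and so
\begin{equation}\label{eq2.5}
u\equiv c\md{\fP_p}\ \Longrightarrow\ N(u)\equiv c^n\md{p}.
\end{equation}

Congruences of the following type underlie the work of Gras \cite{G84}, \cite{G86a}, \cite{G86b}. We include the proofs.

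\begin{lemma}\label{lem2.1}
Let $p$ be a ramified prime.
\\[0.1cm]
(i) If $g,\gamma\in G$ and $v_p(\gamma)>v_p(g)$, then $x_{g\gamma}/x_g\equiv 1\md{\fP_p}$. This applies in particular if $g\notin I_p$ and $\gamma\in I_p$, and in that case also
\[
\gamma(x_g)/x_g\equiv 1\md{\fP_p},\qquad d_{g\gamma}\equiv d_g\not\equiv 0\md{p}.
\]
(ii) If $p$ is tame, then there is an injective homomorphism $\theta_p:I_p\to\Ff_p^*$ such that for $\gamma\in I_p$ and $\sigma,\tau\in I_p\setminus\{1\}$,
\[
\frac{\gamma(x_\sigma)}{x_\sigma}\equiv\theta_p(\gamma)\md{\fP_p},\qquad
\frac{x_\sigma}{x_\tau}\equiv\frac{1-\theta_p(\sigma)}{1-\theta_p(\tau)}\md{\fP_p}.
\]
(iii) If $p$ is wild, then $p-1$ divides $2n$.
\end{lemma}

\begin{proof}
(i) By \eqref{eq2.1} we have $x_{g\gamma}/x_g=1+g(x_\gamma)/x_g$, and the last term has positive valuation at all prime ideals above $p$. If $g\notin I_p$, then $x_g$ is coprime with $p$. The other assertions now follow from the definition of $I_p$ and from \eqref{eq2.5}.

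(ii) Fix $\fp\mid p$ and a uniformizer $\pi$ at $\fp$. Since $p$ is tame, the residue $\theta_p(\gamma)$ of $\gamma(\pi)/\pi$ defines an injective homomorphism $I_p\to(\OO_K/\fp)^*$, which is independent of $\pi$. Moreover $v_p(\sigma)=1$, so all conjugates of $x_\sigma$ are uniformizers at $\fp$. Put $u:=\gamma(x_\sigma)/x_\sigma$. For every $g\in G$ we have
\[
g(u)=\gamma(g(x_\sigma))/g(x_\sigma)\equiv\theta_p(\gamma)\md{\fp}.
\]
Taking for $g$ a Frobenius element at $\fp$, we see that $\theta_p(\gamma)\in\Ff_p$. Letting $g$ vary, we get $u\equiv\theta_p(\gamma)\md{\fP_p}$. The second congruence follows from the first and the identity $x_\sigma-\tau(x_\sigma)=x_\tau-\sigma(x_\tau)$.

(iii) Let $\sigma\in I_p$ have order $p$. Then $\sigma$ lies in the first ramification group, so $\sigma(y)/y\equiv 1\md{\fP_p}$ for all $y\in K^*$. For $k=1,\ldots,p-1$, the unit
\[
x_{\sigma^k}/x_\sigma=\sum_{i=0}^{k-1}\sigma^i(x_\sigma)/x_\sigma
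\]
is therefore congruent to $k$ modulo $\fP_p$. By \eqref{eq2.5} we have $k^{2n}\equiv 1\md{p}$ for all these $k$.
\end{proof}

The next lemma is the sign argument mentioned in the introduction.

\begin{lemma}\label{lem2.2}
Suppose that $n$ is odd. Let $p,q$ be primes, and let $\sigma\in I_p\setminus I_q$ and $\tau\in I_q\setminus I_p$. Then $|d_{\sigma\tau}|\neq|d_{\sigma\tau^{-1}}|$.
\end{lemma}

\begin{proof}
Since $x_{g^{-1}}=-g^{-1}(x_g)$ and $n$ is odd, we have
\begin{equation}\label{eq2.6}
d_{g^{-1}}=-d_g\quad\text{for } g\in G.
\end{equation}
Together with Lemma \ref{lem2.1} (i) this gives
\[
d_{\sigma\tau}\equiv d_\sigma\equiv d_{\sigma\tau^{-1}}\md{q},\qquad
d_{\sigma\tau}\equiv d_\tau\equiv -d_{\sigma\tau^{-1}}\md{p},
\]
and $d_{\sigma\tau}$ is coprime with $pq$. The primes $p,q$ are ramified, hence odd. So the first congruence rules out $d_{\sigma\tau}=-d_{\sigma\tau^{-1}}$, and the second rules out $d_{\sigma\tau}=d_{\sigma\tau^{-1}}$.
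\end{proof}

\section{Application of Dirichlet's unit theorem}\label{section3}

In this section $K$ is an abelian field of odd degree $n$ with Galois group $G$; it need not be monogenic. For a multiplicative abelian group $\Gamma$ we denote by $\Gamma^h$ the group of its $h$-th powers.

If a unit of norm $1$ is congruent to $c\in\Ff_p^*$ modulo $\fP_p$, then $c^n=1$ by \eqref{eq2.5}. We show that much more is true if such units can be found independently for several primes.

\begin{proposition}\label{prop3.1}
Let $H$ be a subgroup of $G$ of order $h$ such that $G/H$ is cyclic of order $e$. Let $\QQ$ be a finite set of primes. For each $p\in\QQ$, let $\Gamma_p$ be a subgroup of $\Ff_p^*$ generated by elements $c$ for which there is $u\in\OO_K^*$ with
\[
N(u)=1,\quad u\equiv c\md{\fP_p},\quad u\equiv 1\md{\fP_q}\ \text{ for } q\in\QQ\setminus\{p\}.
\]
Then $\prod_{p\in\QQ}|\Gamma_p^h|$ divides $e$.
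\end{proposition}

We need the following lemma.

\begin{lemma}\label{lem3.2}
Let $K_0$ be a cyclic field of odd degree $e$, and let $\rho$ generate its Galois group. Let $L$ be a $\rho$-stable group of units of $K_0$ with norm $1$ over $\Qq$. Then the index of $L^{\rho-1}:=\{\rho(u)/u:\,u\in L\}$ in $L$ divides $e$.
\end{lemma}

\begin{proof}
The field $K_0$ is totally real and $-1$ has norm $-1$, so $L$ is free abelian. By Dirichlet's unit theorem, the logarithmic map embeds $L\otimes\Rr$ in the hyperplane of vectors in $\Rr^e$ with coordinate sum $0$. On this hyperplane $\rho$ acts by a cyclic shift, with characteristic polynomial $1+X+\cdots+X^{e-1}$. Hence the characteristic polynomial $f$ of $\rho$ on $L$ divides this polynomial in $\Zz[X]$. The index in question is $|f(1)|$, and this divides $e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3.1}]
Let $K_0$ be the fixed field of $H$, and let $\rho$ generate $G/H$. Let $L$ be the group of those units of $K_0$ of norm $1$ which, for every $p\in\QQ$, are congruent modulo $\fP_p$ to some element of $\Ff_p^*$. Taking residues gives a homomorphism $\phi:L\to\prod_{p\in\QQ}\Ff_p^*$. The group $L$ is $\rho$-stable and $\phi(\rho(u))=\phi(u)$ for $u\in L$. So $|\phi(L)|$ divides $e$ by Lemma \ref{lem3.2}.

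If $u$ and $c$ are as in the proposition, then $N_{K/K_0}(u)$ belongs to $L$. Its image under $\phi$ has coordinate $c^h$ at $p$ and coordinate $1$ elsewhere. Hence $\phi(L)$ contains $\prod_{p\in\QQ}\Gamma_p^h$.
\end{proof}

Lemma \ref{lem3.2} also gives the following classical fact on ambiguous ideals. Such ideals were applied to monogenic cyclic fields already by Payan \cite{P73}.

\begin{lemma}\label{lem3.3}
Suppose that $G$ is cyclic. Then the group of $G$-stable principal fractional ideals of $K$, modulo those generated by rational numbers, has order dividing $n$.
\end{lemma}

\begin{proof}
Let $G=\langle\rho\rangle$ and let $L$ be the group of all units of norm $1$, so that $\OO_K^*=\{\pm1\}\times L$. If $y\OO_K$ is $G$-stable, then $\rho(y)/y\in L$, and the class of $\rho(y)/y$ in $L/L^{\rho-1}$ depends only on the ideal. If this class is trivial, then $y/u\in\Qq$ for some $u\in L$. So our group embeds in $L/L^{\rho-1}$, and Lemma \ref{lem3.2} applies.
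\end{proof}

\section{Lemmas over finite fields}\label{section4}

The first lemma is a variant of \cite[Theorem 1.2]{HP21}, in which the common value of the powers may depend on $b$. The proof is that of Hanson and Petridis, with a slightly different auxiliary polynomial.

\begin{lemma}\label{lem4.1}
Let $p$ be a prime, $D$ a positive integer, and $A,B$ subsets of $\Ff_p$ with $k:=|A|\geq 2$ and $D+k-2<p$. Suppose that for every $b\in B$, the power $(b-a)^D$ has the same value for all $a\in A\setminus\{b\}$. Then
\[
(k-1)|B|<D+|A\cap B|.
\]
\end{lemma}

\begin{proof}
By the non-vanishing of Vandermonde determinants, there are $c_a\in\Ff_p$ ($a\in A$) such that $\sum_a c_aa^j=0$ for $0\leq j\leq k-2$ and $\sum_a c_aa^{k-1}=1$. Put $E:=D+k-2$ and
\[
\Psi(X):=\sum_{a\in A}c_a(X-a)^{E}.
\]
The coefficient of $X^{E-j}$ in $\Psi$ vanishes for $j\leq k-2$, and for $j=k-1$ it equals $\pm\binom{E}{k-1}$. This is non-zero since $k-1\leq E<p$. So $\Psi$ has degree exactly $D-1$.

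Let $b\in B$, and let $\lambda$ be the common value of $(b-a)^D$ for $a\neq b$. Let $0\leq j\leq k-2$ if $b\notin A$, and $0\leq j\leq k-3$ if $b\in A$. Then $(b-a)^{E-j}=\lambda(b-a)^{k-2-j}$ for all $a\in A$. Hence the coefficient of $(X-b)^j$ in the expansion of $\Psi$ at $b$ is
\[
\binom{E}{j}\lambda\sum_{a\in A}c_a(b-a)^{k-2-j}=0.
\]
Thus $\Psi$ has at least $(k-1)|B|-|A\cap B|$ zeros, counted with multiplicity.
\end{proof}

\begin{lemma}\label{lem4.2}
Let $Z$ be a subgroup of $\Ff_p^*$ of odd order $\geq 3$, and let $B$ be a union of cosets of $Z$ other than $Z$. Let $D$ be an odd positive integer such that
\[
(1-\xi\omega)^D=(1-\xi)^D\quad\text{for all } \xi\in B,\ \omega\in Z.
\]
Then $(|Z|-1)|B|<D$.
\end{lemma}

\begin{proof}
We may replace $D$ by $\gcd(D,p-1)$. Then $D$ and $|Z|$ are odd divisors of $p-1$, so $D+|Z|<p$. Since $(\xi^{-1}-\omega)^D=\xi^{-D}(1-\xi)^D$ does not depend on $\omega$, we can apply Lemma \ref{lem4.1} to the disjoint sets $Z$ and $\{\xi^{-1}:\,\xi\in B\}$.
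\end{proof}

The last lemma limits the number of primes that can satisfy a given condition on their roots of unity.

\begin{lemma}\label{lem4.3}
Let $e\geq 3$, and let $R\in\Zz[X]$ with $R(\zeta_e)\neq 0$. Let $\PP$ be a finite set of primes $p\equiv 1\md{e}$ such that $R$ vanishes at all elements of order $e$ of $\Ff_p^*$. Then
\[
\prod_{p\in\PP}p\ \leq\ \max_{\zeta}|R(\zeta)|,
\]
where $\zeta$ runs through the complex primitive $e$-th roots of unity.
\end{lemma}

\begin{proof}
Each $p\in\PP$ splits completely in $\Zz[\zeta_e]$, and $R(\zeta_e)$ lies in all prime ideals above $p$. So $R(\zeta_e)/\prod_{p\in\PP}p$ is a non-zero algebraic integer. One of its conjugates has absolute value $\geq 1$.
\end{proof}

\section{Investigation of fields with a totally ramified prime}\label{section5}

We keep the notation of Section \ref{section2}. Our aim is the following result.

\begin{proposition}\label{prop5.1}
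Let $K$ be a monogenic abelian field of odd degree $n\geq 5$ in which some prime is totally ramified. Then no other prime ramifies in $K$.
\end{proposition}

We begin with the tame case, where the parity of $n$ is irrelevant.

\begin{lemma}\label{lem5.2}
Let $K$ be a monogenic abelian field of degree $n\geq 4$ in which every ramified prime is tame and totally ramified. Then $p-1$ divides $2n$ for every ramified prime $p$.
\end{lemma}

\begin{proof}
All $x_g$ with $g\neq 1$ generate the same ideal, so their quotients are units. The image $A$ of $\theta_p$ is the subgroup of order $n$ of $\Ff_p^*$. By Lemma \ref{lem2.1} (ii) and \eqref{eq2.5}, $(1-\xi)^{2n}$ has the same value for all $\xi\in A\setminus\{1\}$. Hence $(b-a)^{2n}$ has the same value for all distinct $a,b\in A$.

Suppose that $p-1$ does not divide $2n$. Then $p\geq 3n+1$, and Lemma \ref{lem4.1} with $B=A$ and $D=2n$ gives $(n-1)n<3n$. This contradicts $n\geq 4$.
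\end{proof}

\begin{proof}[Proof of Proposition \ref{prop5.1}]
The group $G$ is an inertia group, hence cyclic. Let $\rho$ be a generator.
\\[0.2cm]
{\bf Step 1.} \emph{Every ramified prime is totally ramified.}
\\[0.1cm]
At a totally ramified prime, $x_\rho$ has valuation $1$ or $2$ by \eqref{eq2.4}, while rational numbers have valuation divisible by the odd number $n$. So the class of $x_\rho\OO_K$ in the group of Lemma \ref{lem3.3} has order $n$, and it generates that group.

Suppose that $q$ is a prime with $\{1\}\neq I_q\neq G$, and let $\sigma$ generate $I_q$. Then $x_\sigma\OO_K=rx_\rho^j\OO_K$ for some $r\in\Qq^*$ and $j\in\Zz$. As $\rho\notin I_q$, the number $x_\rho$ is coprime with $q$. It follows that $v_q(\sigma)$ is divisible by $|I_q|\geq 3$, contrary to \eqref{eq2.4}.
\\[0.2cm]
{\bf Step 2.} \emph{If there is a wild prime $p$, then it is the only ramified prime.}
\\[0.1cm]
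By Lemma \ref{lem2.1} (iii), $p-1$ divides $2n$. If $n=p$, then this forces $n=3$. So $p$ is a proper divisor of $n$. Let
\[
Z:=\{\gamma\in G:\, v_p(\gamma)>v_p(\rho)\}.
\]
This is the largest ramification group at $p$ different from $G$. Hence $G/Z$ either has order coprime with $p$, or it is a cyclic group of exponent $p$. In both cases $Z\neq\{1\}$. So $3\leq|Z|\leq n/3$.

Suppose that there are other ramified primes. By Step 1 and \eqref{eq2.3} they are all totally ramified and tame. Let $g\in G\setminus Z$ and $\gamma\in Z$. By Lemma \ref{lem2.1} (i) we have $x_{g\gamma}/x_g\equiv 1\md{\fP_p}$, and at the other ramified primes both $x_{g\gamma}$ and $x_g$ have valuation $1$. So $x_{g\gamma}/x_g$ is a unit. Its norm is congruent to $1$ modulo $p$, hence equal to $1$.

Now let $q\neq p$ be ramified. By Lemma \ref{lem2.1} (ii) and \eqref{eq2.5} we have in $\Ff_q$,
\[
(1-\xi\omega)^n=(1-\xi)^n\quad\text{for } \xi\in\theta_q(G\setminus Z),\ \omega\in\theta_q(Z).
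\]
Lemma \ref{lem4.2} gives $(|Z|-1)(n-|Z|)<n$. But the left-hand side is at least $4n/3$.
\\[0.2cm]
{\bf Step 3.} \emph{If there is no wild prime, then only one prime ramifies.}
\\[0.1cm]
Let $p$ be ramified. By Step 1 and Lemma \ref{lem2.1} (ii), $p-1$ is an even multiple of $n$. By Lemma \ref{lem5.2} it divides $2n$. So $p=2n+1$.
\end{proof}

\section{Investigation of the inertia groups}\label{section6}

This section contains the main part of the proof.

\begin{proposition}\label{prop6.1}
Let $K$ be a monogenic abelian field of odd degree $n\geq 3$. Then some prime is totally ramified in $K$.
\end{proposition}

Throughout the section we assume that $K$ is as in the proposition, but that $I_p\neq G$ for all $p$. We prove four lemmas and then derive a contradiction.

Let $T$ be the union of all inertia groups. It generates $G$, and $d_g=\pm1$ for $g\notin T$. We claim that
\begin{equation}\label{eq6.1}
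\sigma,\tau\in T\ \Longrightarrow\ \sigma\tau\in T\ \text{ or }\ \sigma\tau^{-1}\in T.
\end{equation}
This is clear if $\sigma,\tau$ lie in a common inertia group. If they do not, then Lemma \ref{lem2.2} shows that $|d_{\sigma\tau}|$ and $|d_{\sigma\tau^{-1}}|$ cannot both be $1$.

\begin{lemma}\label{lem6.2}
The group $G$ is a non-cyclic $\ell$-group for some prime $\ell$.
\end{lemma}

\begin{proof}
Let $\MM$ be the set of those inertia groups that are maximal with respect to inclusion. They generate $G$, so there are at least two of them. If $\sigma,\tau$ generate two distinct members of $\MM$, then $\sigma\tau$ and $\sigma\tau^{-1}$ lie in neither of these. So by \eqref{eq6.1} we have in fact $|\MM|\geq 3$.

Denote the Sylow $\ell$-subgroup of a group $I\subseteq G$ by $I(\ell)$. Let $I,J\in\MM$ be distinct. There are primes $\ell,\ell'$ and elements $\sigma\in I(\ell)\setminus J$ and $\tau\in J(\ell')\setminus I$. For every such choice we must have $\ell=\ell'$. Indeed, otherwise $\sigma\tau$ and $\sigma\tau^{-1}$ would generate the same group, and \eqref{eq2.2} would contradict Lemma \ref{lem2.2}. So there is precisely one prime $\ell=\ell(I,J)$ with $I(\ell)\neq J(\ell)$, and neither of $I(\ell),J(\ell)$ contains the other.

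If $I,J,J'\in\MM$ are distinct, then $\ell(I,J)=\ell(I,J')$, since otherwise $J$ and $J'$ would differ at two primes. Hence $\ell$ does not depend on the pair. It follows that there is a cyclic group $C$ of order coprime with $\ell$ such that $I=C\times I(\ell)$ and $I(\ell)\neq\{1\}$ for all $I\in\MM$. Thus $G=C\times G(\ell)$, and $G(\ell)$ is not cyclic.

It remains to show that $C$ is trivial. By \eqref{eq2.3}, a wild prime with inertia group in $\MM$ must be the largest prime factor of $\ell|C|$. Since $|\MM|\geq 3$, there are therefore tame primes $p,q$ such that $I_p,I_q$ are distinct members of $\MM$. Let $\sigma$ generate $I_p$ and let $\gamma\in C$. Then $\gamma(x_\sigma)/x_\sigma$ is a unit of norm $1$. By Lemma \ref{lem2.1} it is congruent to $\theta_p(\gamma)$ modulo $\fP_p$ and to $1$ modulo $\fP_q$. The same holds with $p$ and $q$ interchanged. We apply Proposition \ref{prop3.1} with $H=G(\ell)$, $\Gamma_p=\theta_p(C)$ and $\Gamma_q=\theta_q(C)$, and find that $|C|^2$ divides $|C|$.
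\end{proof}

\begin{lemma}\label{lem6.3}
We have $|T|>(n+1)/2$.
\end{lemma}

\begin{proof}
Put $t:=|T|$. For every subgroup $M$ of $G$, the set $T\cap M$ consists of $1$ and of pairs $\{\tau,\tau^{-1}\}$. So \eqref{eq6.1} gives
\begin{equation}\label{eq6.2}
|T\cap\sigma(T\cap M)|\geq\tfrac12\big(|T\cap M|+1\big)\quad\text{for } \sigma\in T.
\end{equation}
If $M\neq G$, then we can choose $\sigma\in T\setminus M$. The cosets $\sigma M$ and $\sigma^{-1}M$ are distinct since $n$ is odd. Applying \eqref{eq6.2} to $\sigma$ and $\sigma^{-1}$, we obtain $|T\setminus M|\geq|T\cap M|+1$, that is, $|T\cap M|\leq(t-1)/2$.

Let $\psi$ be a non-trivial character of $G$, with kernel $M$. The set $T\setminus M$ is a disjoint union of sets $J\setminus J^\ell$, where $J$ is a cyclic $\ell$-group on which $\psi$ is non-trivial. The sum of $\psi$ over such a set is $0$ or $-|J^\ell|$. Hence
\begin{equation}\label{eq6.3}
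\sum_{\tau\in T}\psi(\tau)\leq|T\cap M|\leq\frac{t-1}{2}.
\end{equation}

Define $\delta(g):=d_g\in\{\pm1\}$ for $g\notin T$ and $\delta(g):=0$ for $g\in T$, and consider
\[
S:=\sum_{g\in G}\sum_{\tau\in T}\delta(g)\delta(g\tau).
\]
Put $\widehat{\delta}(\psi):=\sum_g\delta(g)\psi(g)$. By \eqref{eq2.6}, $\widehat{\delta}$ vanishes at the trivial character. So by \eqref{eq6.3} and Parseval's identity,
\[
S=\frac1n\sum_{\psi\neq 1}|\widehat{\delta}(\psi)|^2\sum_{\tau\in T}\psi(\tau)\leq(n-t)\,\frac{t-1}{2}.
\]

On the other hand, if $\tau\in T$ and $g,g\tau\notin T$, then $\delta(g\tau)=\delta(g)$. Indeed, by Lemma \ref{lem2.1} (i) these two signs are congruent modulo an odd prime. So $S$ is the number of pairs $(g,\tau)$ with $\tau\in T$ and $g,g\tau\notin T$. The pairs with $\tau\in T$, $g\notin T$ and $g\tau\in T$ correspond to the pairs $(\sigma,\tau)\in T\times T$ with $\sigma\tau^{-1}\notin T$. By \eqref{eq6.2} with $M=G$, there are at most $t(t-1)/2$ of these. Hence
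\[
S\geq(n-t)t-\frac{t(t-1)}{2}.
\]
The two bounds for $S$ give $(n-t)(t+1)\leq t(t-1)$. Since $t>1$, it follows that $n-t<t-1$.
\end{proof}

We fix some further notation. Let $e=\ell^a$ be the exponent of $G$ and put
\[
h:=n/e=\ell^b.
\]
Then $b\geq 1$, and $G$ has a subgroup of order $h$ with cyclic quotient. So Proposition \ref{prop3.1} can be applied with these values of $e$ and $h$. Let $s$ be the number of factors of order $e$ in a decomposition of $G$ into cyclic groups. Finally, let $m$ be the number of distinct inertia groups of order $e$.

\begin{lemma}\label{lem6.4}
(i) If $s=1$, then $m>3h/8$.
\\[0.1cm]
(ii) If $s\geq 2$, then $m>h/2$. If moreover $\ell=3$, then $m>7h/12$.
\\[0.1cm]
(iii) If $a=1$, then $m\geq(h+3)/2$.
\end{lemma}

\begin{proof}
The elements of order less than $e$ form a subgroup $M$ of index $\ell^s$. Each element of $T\setminus M$ generates an inertia group of order $e$, so
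\[
|T\setminus M|=me(\ell-1)/\ell.
\]

(i) Each of the $\ell-1$ non-trivial cosets of $M$ contains an element of $T$. So \eqref{eq6.2} gives $|T\setminus M|\geq\frac12(\ell-1)|T\cap M|$, that is, $|T\setminus M|\geq\frac{\ell-1}{\ell+1}|T|$. By Lemma \ref{lem6.3} we obtain $m>\frac{\ell}{2(\ell+1)}h\geq 3h/8$.

(ii) By Lemma \ref{lem6.3} we have $|T\setminus M|>n/2-n/\ell^2$. Hence $m>\frac{\ell^2-2}{2\ell(\ell-1)}h$, which implies both assertions.

(iii) Here $M=\{1\}$ and $n=\ell h$, so
\[
m=\frac{|T|-1}{\ell-1}>\frac{\ell h-1}{2(\ell-1)}\geq\frac{h+1}{2}.
\]
The right-hand side is an integer.
\end{proof}

The only prime that can be wild is $\ell$, and by Lemma \ref{lem2.1} (iii) this can happen only if $\ell=3$. Put $w:=1$ if $\ell=3$ and $w:=0$ otherwise. For each inertia group of order $e$ other than $I_\ell$ we choose one prime having this inertia group. In this way we get a set $\PP$ of tame primes, with pairwise distinct inertia groups, such that
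\begin{equation}\label{eq6.4}
|\PP|\geq m-w,\qquad p\equiv 1\md{2e}\ \text{ for } p\in\PP.
\end{equation}

Suppose for the moment that $a\geq 2$. For $p\in\PP$, let $Z_p$ be the subgroup of order $\ell$ of $I_p$. We divide $\PP$ into \emph{classes}, by putting $p$ and $q$ in the same class if $Z_p=Z_q$. Since $Z_p$ is contained in $G^{e/\ell}\cong(\Zz/\ell\Zz)^s$, the number of classes is at most
\[
\nu:=\frac{\ell^s-1}{\ell-1}.
\]
For $p\in\PP$, let $\Gamma_p$ be the subgroup of $\Ff_p^*$ generated by the quotients
\[
\frac{1-\xi\omega}{1-\xi},\qquad\text{where $\xi\in\Ff_p^*$ has order $e$ and $\omega^\ell=1$.}
\]
Further, put $\kappa:=1+e/\ell$.

\begin{lemma}\label{lem6.5}
Suppose that $a\geq 2$.
\\[0.1cm]
(i) For every class $\QQ$, the product $\prod_{p\in\QQ}|\Gamma_p^h|$ divides $e$.
\\[0.1cm]
(ii) For every $p\in\PP$, the order of $\Gamma_p$ divides $n$ and is at least $\ell e$.
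\\[0.1cm]
(iii) If $e=9$, then $|\Gamma_p|\geq 81$ for every $p\in\PP$.
\end{lemma}

\begin{proof}
Let $p\in\PP$, let $\sigma$ be a generator of $I_p$, and let $\gamma\in Z_p$. Since $a\geq 2$, also $\sigma\gamma$ generates $I_p$. So $u:=x_{\sigma\gamma}/x_\sigma$ is a unit. We first show that
\begin{equation}\label{eq6.5}
N(u)=1.
\end{equation}
For $g\neq 1$ put $\ve(g):=d_{g^\kappa}/d_g$. This is $\pm1$ by \eqref{eq2.2}. Choose a prime $q$ with $I_q\not\subseteq I_p$ and an element $\tau\in I_q\setminus I_p$. We have $\sigma\notin I_q$, because $|I_q|\leq e$. Applying Lemma \ref{lem2.1} (i), first modulo $q$ and then modulo $p$, we get $\ve(\sigma)=\ve(\sigma\tau)=\ve(\tau)$. So $\ve$ takes a single value $\ve_0$ on the generators of $I_p$. Now $\kappa^i\equiv 1+ie/\ell\md{e}$. Hence $\sigma^{\kappa^i}$ runs through $\sigma Z_p$ for $i=0,\ldots,\ell-1$, and $\sigma^{\kappa^\ell}=\sigma$. The latter gives $\ve_0^\ell=1$, so $\ve_0=1$. Thus $d_g$ is constant on $\sigma Z_p$, which proves \eqref{eq6.5}.

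(i) By Lemma \ref{lem2.1} (ii), the residues modulo $\fP_p$ of the units $u$ are precisely the given generators of $\Gamma_p$. If $q\neq p$ lies in the class of $p$, then $\gamma\in I_q$ and $\sigma\notin I_q$, so $u\equiv 1\md{\fP_q}$. Now apply Proposition \ref{prop3.1}.

(ii) By \eqref{eq6.5} and \eqref{eq2.5}, the cyclic group $\Gamma_p$ has order dividing $n$. We apply Lemma \ref{lem4.2} with $D=|\Gamma_p|$, with $Z$ the subgroup of order $\ell$ of $\Ff_p^*$, and with $B$ the set of elements of order $e$. This gives $|\Gamma_p|>(\ell-1)^2e/\ell>e$. Since $|\Gamma_p|$ is a power of $\ell$, it is at least $\ell e$.

(iii) Suppose not. Then $(1-X)^{27}-(1-X^4)^{27}$ vanishes at all elements of order $9$ of $\Ff_p^*$. So its remainder on division by $X^9-1$ is divisible by $1+X^3+X^6$ in $\Ff_p[X]$. Write
\[
(1-X)^{27}\equiv\sum_{j=0}^8c_jX^j\md{X^9-1}.
\]
The coefficients of $X,X^4,X^7$ in that remainder are $c_1-c_7$, $c_4-c_1$ and $c_7-c_4$. They are congruent to one another modulo $p$ and have sum $0$. As $p\neq 3$, they are divisible by $p$. However,
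\begin{align*}
c_1&=-\tbinom{27}{1}+\tbinom{27}{10}-\tbinom{27}{19}=6216183,\\
c_4&=\tbinom{27}{4}-\tbinom{27}{13}+\tbinom{27}{22}=-19960020,\\
c_7&=-\tbinom{27}{7}+\tbinom{27}{16}-\tbinom{27}{25}=12149514.
\end{align*}
So $c_1-c_4=3^7\cdot 11969$ and $c_7-c_1=3^7\cdot 2713$, while $11969$ and $2713$ are coprime. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop6.1}]
We distinguish four cases.
\\[0.2cm]
{\bf Case 1.} $a=1$.
\\
First let $\ell=3$. The prime $2$ is unramified and has residue degree $1$ or $3$. So $\alpha^8-\alpha\in2\OO_K$. Since $\alpha$ generates the $n$-dimensional $\Ff_2$-algebra $\OO_K/2\OO_K$, we get $n\leq 8$. But $n\geq 9$.

Next let $\ell\geq 5$, so that $w=0$. For $p\in\PP$, let $\Delta_p$ be the subgroup of $\Ff_p^*$ generated by the elements $(1+\xi)^2$ with $\xi$ of order $\ell$. For $g\neq 1$ let $\eta_g$ be the unit $x_{g^2}/x_g$. Take distinct $p,q\in\PP$. For $\sigma\in I_p\setminus\{1\}$ and $\tau\in I_q\setminus\{1\}$ put
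\[
u_{\sigma,\tau}:=\Big(\frac{\eta_\sigma\eta_\tau}{\eta_{\sigma\tau}}\Big)^2.
\]
This is a unit of norm $1$. By Lemma \ref{lem2.1} (i) we have $\eta_\tau/\eta_{\sigma\tau}\equiv 1\md{\fP_p}$ and $\eta_\sigma/\eta_{\sigma\tau}\equiv 1\md{\fP_q}$. So by Lemma \ref{lem2.1} (ii),
\[
u_{\sigma,\tau}\equiv(1+\theta_p(\sigma))^2\md{\fP_p},\qquad
u_{\sigma,\tau}\equiv(1+\theta_q(\tau))^2\md{\fP_q}.
\]
By \eqref{eq2.5}, $\Delta_p$ and $\Delta_q$ are $\ell$-groups. Since $\prod_{\tau\neq 1}(1+\theta_q(\tau))=1$, the unit $\prod_{\tau\neq 1}u_{\sigma,\tau}$ is congruent to $1$ modulo $\fP_q$. Modulo $\fP_p$ it is congruent to $(1+\theta_p(\sigma))^{2(\ell-1)}$, and as $\sigma$ varies, these residues generate $\Delta_p$. The same holds with $p$ and $q$ interchanged. By Proposition \ref{prop3.1}, $|\Delta_p^h|\cdot|\Delta_q^h|$ divides $\ell$.

It follows that $\Delta_p^h$ is trivial for all $p\in\PP$ with at most one exception. By Lemma \ref{lem6.4} (iii), this holds for at least $(h+1)/2$ primes. We apply Lemma \ref{lem4.3} to these primes, with $R=(1+X)^{2h}-1$. For a primitive $\ell$-th root of unity $\zeta$ we have $R(\zeta)=|1+\zeta|^{2h}-1$, since $\ell$ divides $h$. This is non-zero since $\ell\geq 5$. So the product of our primes is at most $4^h$. But by \eqref{eq6.4} they are all at least $11$, and all but the smallest exceed $16$. Hence their product is at least $11\cdot 16^{(h-1)/2}>4^h$, a contradiction.
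\\[0.2cm]
{\bf Case 2.} $a\geq 2$ and $b>a$.
\\
By Lemma \ref{lem6.5} (i), each class contains at most $a$ primes $p$ for which $\Gamma_p^h$ is non-trivial. So the number $m_0$ of $p\in\PP$ for which $\Gamma_p^h$ is trivial satisfies $m_0\geq m-w-a\nu$. We claim that
\begin{equation}\label{eq6.6}
m_0>h/4.
\end{equation}
If $s=1$, then $\nu=1$ and $h\geq 3^{a+1}\geq 8(a+1)$. So $w+a\nu\leq h/8$, and \eqref{eq6.6} follows from Lemma \ref{lem6.4} (i). If $s\geq 2$, then
\[
b\geq\max\big(a+1,\,a(s-1)\big)\geq a+s-1.
\]
For $\ell=3$ we get $w+a\nu\leq a3^s/2\leq 3^{a+s-2}\leq h/3$. For $\ell\geq 5$ we get $w+a\nu\leq a\ell^s/4\leq h/4$. In both situations \eqref{eq6.6} follows from Lemma \ref{lem6.4} (ii).

We apply Lemma \ref{lem4.3} to these $m_0$ primes, with $R=(1-X)^h-(1-X^\kappa)^h$. Since $\kappa\not\equiv\pm1\md{e}$, we have $|1-\zeta_e|\neq|1-\zeta_e^\kappa|$, and so $R(\zeta_e)\neq 0$. Hence the product of our primes is at most $2^{h+1}$. But $e\geq 9$, so by \eqref{eq6.4} they are all at least $19$, and all but the smallest are at least $37$. By \eqref{eq6.6} and $h\geq 27$, their product exceeds $2^{5m_0-1}>2^{h+1}$, a contradiction.
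\\[0.2cm]
\indent In the remaining two cases we have $a\geq 2$ and $b\leq a$. Then Lemma \ref{lem6.5} (ii) gives $|\Gamma_p^h|\geq\ell^{a+1-b}$ for all $p\in\PP$. So by Lemma \ref{lem6.5} (i), each class has at most $a/(a+1-b)\leq b$ elements, and thus
\begin{equation}\label{eq6.7}
m\leq w+b\nu.
\end{equation}
{\bf Case 3.} $a\geq 2$, $b\leq a$ and $s\geq 2$.
\\
Then $G\cong(\Zz/e\Zz)^2$, so that $b=a$ and $\nu=\ell+1$. If $\ell\geq 5$, then \eqref{eq6.7} and Lemma \ref{lem6.4} (ii) give $\ell^a/2<a(\ell+1)$, which is false. If $\ell=3$, they give $7\cdot 3^a/12<1+4a$, so $a=2$ and $e=h=9$. By Lemma \ref{lem6.5} (iii) we then have $|\Gamma_p^h|\geq e$, so each class has at most one element. Hence $m\leq 5$, whereas $m>21/4$ by Lemma \ref{lem6.4} (ii).
\\[0.2cm]
{\bf Case 4.} $a\geq 2$, $b\leq a$ and $s=1$.
\\
Now \eqref{eq6.7} and Lemma \ref{lem6.4} (i) give $3\ell^b/8<w+b$. This forces $\ell=3$ and $b=1$, so that $n=3e$. By Lemma \ref{lem6.4} (i) we have $m\geq 2$. So we can choose $p\in\PP$ and a prime $q$ such that $I_q\neq I_p$ and $|I_q|=e$. By Lemma \ref{lem6.5} (ii) and (iii) we cannot have $e=9$. Hence $e\geq 27$.

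The group $Z:=I_p\cap I_q$ has order $e/3$. Let $\sigma$ generate $I_p$ and let $\gamma\in Z$. Then $\sigma\gamma$ also generates $I_p$, so $x_{\sigma\gamma}/x_\sigma$ is a unit. It is congruent to $1$ modulo $\fP_q$, so its norm is $1$. By Lemma \ref{lem2.1} (ii) and \eqref{eq2.5}, we obtain $(1-\xi\omega)^n=(1-\xi)^n$ for all $\xi\in\Ff_p^*$ of order $e$ and all $\omega\in\theta_p(Z)$. Lemma \ref{lem4.2} gives
\[
\Big(\frac e3-1\Big)\cdot\frac{2e}{3}<3e,
\]
which is false for $e\geq 27$.

All cases have led to a contradiction, so the proposition is proved.
\end{proof}

\section{Proof of Theorems \ref{thm1.1}--\ref{thm1.3}}\label{section7}

The rings of integers of $\Qq(\zeta_f)$ and $\Qq(\zeta_f)^+$ are $\Zz[\zeta_f]$ and $\Zz[\zeta_f+\zeta_f^{-1}]$, see \cite[Theorem 2.6 and Proposition 2.16]{W97}. So in Theorems \ref{thm1.1} and \ref{thm1.2} we only have to prove that the stated conditions are necessary.

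\begin{proof}[Proof of Theorem \ref{thm1.2}]
Suppose that $K$ is monogenic. The prime $p$ is totally ramified in $K$, and no other prime ramifies. Hence $p-1$ divides $2n$, by Lemma \ref{lem2.1} (iii) if $p$ is wild and by Lemma \ref{lem5.2} if $p$ is tame. Since $n$ divides $p^{k-1}(p-1)$, it follows that $n=p^{j-1}(p-1)$ or $n=\frac12p^{j-1}(p-1)$ for some $j$ with $1\leq j\leq k$. The field $\Qq(\zeta_{p^k})$ is cyclic, so it has only one subfield of degree $n$. This is $\Qq(\zeta_{p^j})$ in the first case and $\Qq(\zeta_{p^j})^+$ in the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Suppose that $K$ is monogenic. By Propositions \ref{prop6.1} and \ref{prop5.1}, precisely one prime $p$ ramifies in $K$, and $p$ is odd since $n$ is odd. By the Kronecker--Weber theorem, $K$ lies in a cyclotomic field whose conductor is a power of $p$. As $n$ is odd, Theorem \ref{thm1.2} gives $K=\Qq(\zeta_{p^k})^+$ for some $k\geq 1$. Finally, $n=\frac12p^{k-1}(p-1)$ is odd only if $p\equiv 3\md{4}$.
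\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
By Theorem \ref{thm1.1}, the monogenic abelian fields of degree $n$ are the cyclic fields $\Qq(\zeta_{p^k})^+$ with $p$ an odd prime and $p^{k-1}(p-1)=2n$. If $k=1$, then $p=2n+1$. If $k\geq 2$, then $p$ is the largest prime factor of $n$, and this determines $k$. So there are at most two such fields.
\end{proof}

\end{document}
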